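\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Computable randomness and bi-Lipschitz monotone maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $z\in\R^n$ is computably random exactly when every computable bi-Lipschitz monotone map of $\R^n$ has all its partial derivatives at $z$. In particular, the effective form of Rademacher's Theorem has a converse in every dimension.
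\end{abstract}

\maketitle

\section{Introduction}

We study how regular a computable function can be while failing to be differentiable at a given non-random point. On the real line, computable randomness is characterised by differentiability of computable nondecreasing functions \cite{BMN}, and also of computable Lipschitz functions \cite{FKNS}. Galicki extended the first characterisation to $\R^n$, where $f:\R^n\to\R^n$ is called \emph{monotone} if $\ip{f(x)-f(y)}{x-y}\ge0$ for all $x,y$.

\begin{theorem}[Main theorem of \cite{G15}; see also \cite{G15b,G16}]\label{t:galicki}
A point $z\in\R^n$ is computably random $\iff$ all computable monotone maps $f:\R^n\to\R^n$ are differentiable at $z$.
\end{theorem}

Brattka, Miller and Nies asked whether the Lipschitz characterisation extends to $\R^n$ (Section 7.3 of the long version of \cite{BMN}). Galicki and Turetsky \cite{GT} proved that computable Lipschitz functions are differentiable at computably random points. As far as we know, the converse has been open for every $n\ge2$. The non-differentiable maps of \cite{G15} do not settle it, because the regularity theory used there gives only H\"older continuity.

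We answer the question by strengthening Theorem \ref{t:galicki} as follows. Write $I$ for the identity, and note that a map with $\Lip(f-I)<1$ is monotone and bi-Lipschitz.

\begin{theorem}\label{t:main}
Let $n\ge1$, $0<\epsilon<1$ and $z\in\R^n$. The following are equivalent:
\begin{enumerate}
\item $z$ is computably random;
\item every computable monotone $f:\R^n\to\R^n$ is differentiable at $z$;
\item every computable Lipschitz $f:\R^n\to\R$ is differentiable at $z$;
\item every computable Lipschitz $f:\R^n\to\R$ has all its partial derivatives at $z$;
\item every computable $f:\R^n\to\R^n$ with $\Lip(f-I)\le\epsilon$ has directional derivatives at $z$ in some $n$ linearly independent directions.
\end{enumerate}
\end{theorem}

Moreover, one map serves for all the points caught by a given test.

\begin{theorem}\label{t:uniform}
For every computable martingale $M$ and every $\epsilon>0$ there is a computable $f:\R^n\to\R^n$ with $\Lip(f-I)\le\epsilon$ and the following property. Whenever $M$ succeeds on a binary expansion of $z$, the directions in which $f$ has a directional derivative at $z$ lie in a proper linear subspace of $\R^n$.
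\end{theorem}

The proof also shows that every Lebesgue null set in $\R^n$ consists of non-differentiability points of a single Lipschitz map $\R^n\to\R^n$ (Corollary \ref{c:null}). For $n=2$ this is due to Alberti, Cs\"ornyei and Preiss \cite{ACP05,ACP10}. For $n\ge3$ it was announced by Cs\"ornyei and Jones (see \cite{PS}); we know of no published proof, and we do not use the announcement. The version for singular measures was proved by De Philippis and Rindler \cite{DR}, building on \cite{AM}.

The argument has two steps. In Section \ref{s:transport} we solve an optimal transport problem with a constraint on the Hessian of the potential. This produces small computable Lipschitz maps that are steep at the non-random points. In Section \ref{s:construction} we combine infinitely many of these maps while keeping the Lipschitz constant bounded.

\section{Transport potentials with bounded Hessian}\label{s:transport}

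\begin{notation}
Let $\T^n=\R^n/\Z^n$, with projection $\pi$ and Lebesgue measure $\lambda$. Functions on $\T^n$ are identified with periodic functions on $\R^n$. A map of $\R^n$ that commutes with integer translations is also regarded as a map of $\T^n$. We write $B_s(z)$ for a closed ball, $T\#\mu$ for an image measure, $\|\cdot\|$ for the operator norm, and $a_+=\max(a,0)$. The letters $e$ and $h$ always stand for unit vectors. For $t>0$ put
\[
\Delta_tf(x,h)=\frac{f(x+th)-f(x)}{t}.
\]
\end{notation}

Until Subsection \ref{ss:application}, we fix a Borel probability measure $\mu$ on $\T^n$ which is computable, meaning that $u\mapsto\int u\,d\mu$ is computable on $C(\T^n)$. The points of interest form the set
\[
E_\mu=\Big\{z\in\R^n:\ \limsup_{s\to0}s^{-n}\mu(\pi B_s(z))=\infty\Big\}.
\]

\subsection{The variational problem and overview of the proof}

We are looking for a periodic function $u$ whose Hessian lies between $-\delta I$ and $I$, and whose gradient has slope close to $1$, in some direction and at some scale, at each point of $E_\mu$.

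\begin{example}[On the real line]
Let $n=1$ and let $\mu$ be the Dirac mass at $0$. We can take $u''=1$ on an interval of length $\delta/(1+\delta)$ centred at $0$, and $u''=-\delta$ on the rest of the circle. The map $I-u'$ collapses that interval to a point.
\end{example}

Fix $\delta\in(0,1)$. Let $\cS$ be the set of $u\in C(\T^n)$ for which $u(x)-\frac12|x|^2$ is concave. Let $\cC_\delta$ be the set of $u\in\cS$ for which $u(0)=0$ and $u(x)+\frac\delta2|x|^2$ is convex. For $u\in C(\T^n)$ define
\[
Qu(p)=\min_{x\in\R^n}\Big(u(x)+\frac\delta2|x-p|^2\Big),\qquad
J(u)=\int u\,d\mu-\int Qu\,d\lambda .
\]
Minimising $J$ over all of $C(\T^n)$ is the Kantorovich dual of the quadratic transport problem between $\mu$ and $\lambda$. We minimise over $\cS$ instead. The minimiser $u$ is unique up to a constant, and this makes it computable. Its optimality condition then forces $I-\nabla u$ to nearly collapse a segment starting at each point of $E_\mu$.

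This variational problem is a periodic variant of the dual problem that Gozlan and Juillet \cite{GJ} used to study Wasserstein projections in the convex order (see also \cite{ACJ}); the Lipschitz bound for the optimal map appears in their work. A related collapsing result is due to G\'asp\'ar \cite{Gas}. Using proximal maps and a fixed point argument, he shows that a compact null set can be sent into finitely many hyperplanes by a $1$-Lipschitz map uniformly close to $I$. We need a canonical map that depends effectively on a measure, and we prove its properties directly.

\begin{fact}\label{f:basic}
Let $u\in\cC_\delta$. Then $u$ is $C^1$ and:
\begin{enumerate}
\item[(a)] $\Lip(\nabla u)\le1$ and $\Lip(\nabla u-\frac12I)\le\frac12+\delta$;
\item[(b)] the map $F=(\nabla u+\delta I)/(1+\delta)$ satisfies $|\Delta_tF(x,h)|^2\le\ip{\Delta_tF(x,h)}{h}$; in particular, $\Lip(F)\le1$ and $\ip{\Delta_t\nabla u(x,h)}{h}\ge-\delta$;
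\item[(c)] $|\partial_iu|\le\delta$ for every $i$.
\end{enumerate}
\end{fact}

\begin{proof}
The Hessians of the mollifications of $u$ have eigenvalues in $[-\delta,1]$. Passing to the limit gives $u\in C^1$, part (a), and $\Lip(F-\frac12I)\le\frac12$. Squaring the last inequality gives (b). On a line parallel to the $i$-th axis, $\partial_iu$ is $1$-periodic, has a zero, and has slopes at least $-\delta$. This gives (c).
\end{proof}

\subsection{Uniqueness and computability of the minimiser}

The operator $Q$ is order preserving and concave, and it commutes with adding constants. So $J$ is convex, is $2$-Lipschitz for the supremum norm, and is unchanged when a constant is added to $u$. Since $Qu(p)-\frac\delta2|p|^2$ is concave, the periodic function $Qu$ is Lipschitz. If $Qu$ is differentiable at $p$, then any $x$ attaining the minimum in $Qu(p)$ satisfies $\nabla Qu(p)=\delta(p-x)$. Thus for almost every $p$ the minimum is attained only at
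\begin{equation}\label{e:X}
X_u(p)=p-\nabla Qu(p)/\delta .
\end{equation}

\begin{lemma}\label{l:unique}
$J$ has exactly one minimiser $u_\delta$ in $\cC_\delta$. Moreover, $J(u_\delta)\le J(u)$ for all $u\in\cS$.
\end{lemma}

\begin{proof}
The set $\cC_\delta$ is nonempty and convex, and it is compact by Fact \ref{f:basic}(c). So a minimiser exists. We use the double envelope of Lasry and Lions \cite{LL},
\[
\hat u(x)=\max_p\Big(Qu(p)-\frac\delta2|x-p|^2\Big).
\]
It is immediate that $\hat u\le u$, that $Q\hat u=Qu$, and that $\hat u(x)+\frac\delta2|x|^2$ is convex. If $u\in\cC_\delta$, then $x$ attains the minimum in $Qu(p)$ for $p=x+\nabla u(x)/\delta$, and hence $\hat u=u$.

Suppose $v,w$ are minimisers in $\cC_\delta$, and let $u=(v+w)/2$. We have $Qu\ge(Qv+Qw)/2$, and minimality together with continuity forces equality everywhere. A point attaining the minimum in $Qu(p)$ therefore attains it in both $Qv(p)$ and $Qw(p)$. By \eqref{e:X}, $\nabla Qv=\nabla Qw$ almost everywhere, so $Qv-Qw$ is constant. Then $v-w=\hat v-\hat w$ is constant, and it vanishes at $0$.

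Now let $u\in\cS$, so that $c(x)=u(x)-\frac12|x|^2$ is concave. With $\kappa=\delta/(1+\delta)$ we have the identity
\[
\frac12|x|^2+\frac\delta2|x-p|^2=\frac\kappa2|p|^2+\frac{1+\delta}2|x-\kappa p|^2 .
\]
It shows that
\[
b(p):=Qu(p)-\frac\kappa2|p|^2=\min_y\Big(c(y+\kappa p)+\frac{1+\delta}2|y|^2\Big)
\]
is concave, and that
\[
\hat u(x)-\frac12|x|^2=\max_p\Big(b(p)-\frac{1+\delta}2|x-\kappa p|^2\Big).
\]
The last bracket is jointly concave in $(x,p)$, so its maximum over $p$ is concave in $x$. Hence $\hat u-\hat u(0)\in\cC_\delta$, and $J(u_\delta)\le J(\hat u)\le J(u)$.
\end{proof}

The next proof follows the compactness argument used for the effective Brenier theorem in \cite{G15}. It is the only place where computability of $\mu$ is needed.

\begin{lemma}\label{l:computable}
The functions $u_\delta$ and $\nabla u_\delta$ are computable, uniformly in rational $\delta\in(0,1)$.
\end{lemma}

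\begin{proof}
Let $\cL$ be the set of $u\in C(\T^n)$ that vanish at $0$ and are $1$-Lipschitz in each variable. Round the values of such a function on $2^{-k}\Z^n$ down to multiples of $2^{-k}$, and interpolate multilinearly. The possible results form an explicit finite $(n+1)2^{-k}$-net in $\cL$. So $\cL$ is an effectively compact computable metric space. The functional $J$ is computable on it, since the minimum defining $Qu(p)$ may be taken over $p+[-\frac12,\frac12]^n$.

The set $\cC_\delta$ is a $\Pi^0_1$ subset of $\cL$, defined by the inequalities
\[
-\delta|y|^2\le u(x+y)+u(x-y)-2u(x)\le|y|^2\qquad(x,y\in\mathbb Q^n).
\]
Enumerate the trigonometric polynomials $w_0,w_1,\dots$ with rational coefficients that vanish at $0$ and whose Hessians have eigenvalues in $(-\delta,1)$ everywhere. This can be done effectively, because the last condition is $\Sigma^0_1$. These polynomials are dense in $\cC_\delta$. Indeed, given $u\in\cC_\delta$, take a Fej\'er mean, multiply it by a number slightly less than $1$, make the coefficients rational, and subtract the value at $0$. Therefore
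\[
\{u_\delta\}=\{u\in\cC_\delta:\ J(u)\le J(w_i)\text{ for all }i\}
\]
is a $\Pi^0_1$ set. A basic open ball contains $u_\delta$ exactly when, together with the complement of this set, it covers $\cL$. By effective compactness we can enumerate such balls, so $u_\delta$ is computable. All of this is uniform in $\delta$. Finally, since $\Lip(\nabla u_\delta)\le1$, difference quotients with step $t$ approximate the partial derivatives of $u_\delta$ within $t$.
\end{proof}

\subsection{A domination property}

\begin{lemma}\label{l:domination}
Let $u=u_\delta$ and $T=I-\nabla u$. Then $T\#\mu\le(1+1/\delta)^n\,T\#\lambda$ on $\T^n$.
\end{lemma}

\begin{proof}
Define a continuous periodic function by $w(a)=\max_x\big(u(x)-\frac12|x-a|^2\big)$. The bracket is concave and $C^1$ in $x$, so $x$ is a maximiser exactly when $T(x)=a$. In other words,
\begin{equation}\label{e:w}
u(x)\le w(a)+\tfrac12|x-a|^2,\quad\text{with equality if and only if }a=T(x).
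\end{equation}
Let $\xi\in C(\T^n)$ be nonnegative. For $t>0$ put
\[
v_t(x)=\min_a\big(w(a)-t\xi(a)+\tfrac12|x-a|^2\big).
\]
Then $v_t\in\cS$, and $v_t\le u-t\,\xi\circ T$ by \eqref{e:w}. Lemma \ref{l:unique} gives $J(u)\le J(v_t)$, and so
\begin{equation}\label{e:variation}
\int\xi\circ T\,d\mu\le\int\frac{Qu-Qv_t}{t}\,d\lambda .
\end{equation}

Write $X=X_u$, and fix a point $p$ at which $Qu$ is differentiable. The function
\[
G(x,a)=w(a)+\tfrac12|x-a|^2+\tfrac\delta2|x-p|^2
\]
is continuous and coercive. By \eqref{e:X} and \eqref{e:w}, its minimum is $Qu(p)$ and is attained only at $(X(p),T(X(p)))$. Also, $Qv_t(p)$ is the minimum of $G(x,a)-t\xi(a)$. If that minimum is attained at $(x_t,a_t)$, then
\[
0\le Qu(p)-Qv_t(p)\le t\xi(a_t),\qquad G(x_t,a_t)\le Qu(p)+t\|\xi\|_\infty .
\]
The last inequality implies that $a_t\to T(X(p))$ as $t\to0$. The integrand on the right of \eqref{e:variation} is bounded by $\|\xi\|_\infty$, so the reverse Fatou lemma yields
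\[
\int\xi\circ T\,d\mu\le\int\xi\circ T\,d(X\#\lambda).
\]
Finally, let $P=I+\nabla u/\delta$, a $(1+1/\delta)$-Lipschitz map of $\T^n$. The first order condition at $X(p)$ says that $P(X(p))=p$. Hence $X^{-1}(D)\subseteq P(D)$ for every Borel set $D\subseteq\T^n$, and so $X\#\lambda\le(1+1/\delta)^n\lambda$.
\end{proof}

\subsection{Main estimate}

\begin{theorem}\label{t:steep}
For every $z\in E_\mu$ there are $r>0$ and a unit vector $e$ such that
\[
\ip{\Delta_r\nabla u_\delta(z,h)}{h}\ge\ip eh_+^2-2\delta\quad\text{for all unit vectors }h.
\]
\end{theorem}

\begin{proof}
Let $T=I-\nabla u_\delta$ and $\tau=\delta/3$. We claim that some $y\ne z$ satisfies $|T(y)-T(z)|\le\tau^2|y-z|$. Suppose not. Since $T$ is $2$-Lipschitz and commutes with integer translations, on the torus we then have
\[
\pi B_s(z)\subseteq T^{-1}\big(\pi B_{2s}(T(z))\big)\subseteq\pi B_{2s/\tau^2}(z)\quad\text{for all }s>0.
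\]
Lemma \ref{l:domination} gives $\mu(\pi B_s(z))=O(s^n)$, contrary to $z\in E_\mu$.

Take such a $y$, write $y=z+\ell e$ with $\ell>0$, and let $r=\tau\ell$. The map $F=I-T/(1+\delta)$ of Fact \ref{f:basic}(b) is $1$-Lipschitz, and $|F(y)-F(z)|\ge(1-\tau^2)\ell$. As $|e-\tau h|\le1-\tau\ip eh+\tau^2/2$, we get
\[
|F(z+rh)-F(z)|\ge(1-\tau^2)\ell-\ell|e-\tau h|\ge r\big(\ip eh-\delta/2\big).
\]
Therefore $\ip{\Delta_rF(z,h)}{h}\ge|\Delta_rF(z,h)|^2\ge\big(\ip eh_+^2-\delta\big)_+$. The theorem follows, because $\nabla u_\delta=(1+\delta)F-\delta I$.
\end{proof}

\section{Non-differentiable Lipschitz maps from $\R^n$ to $\R^n$}\label{s:construction}

\subsection{The main idea}

Suppose that near some point $f$ is close to an affine map with linear part $A$, where $\|A\|\le L$ and $L\ge1$. Write $A=OS$, with $O$ orthogonal and $S$ symmetric and positive semidefinite. If $\Lip(v-\frac12I)\le\frac12+\delta$, then
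\[
\Lip(A-Ov)\le\|S-\tfrac12I\|+\Lip(v-\tfrac12I)\le L+\delta .
\]
So subtracting $O\nabla u_\delta$ from $f$ changes slopes at the points of $E_\mu$ by a definite amount, while the Lipschitz bound hardly grows. We will repeat this operation infinitely often.

The matrix $O$ cannot be chosen continuously in $A$. We therefore use a partition of unity on the space of matrices, and we place the perturbations for different pieces at separated scales so that they cannot cancel. Between perturbations we smooth the map on a neighbourhood of $E_\mu$, gently enough to keep the slopes already created. Alternating perturbation with smoothing is a familiar way to build non-differentiable Lipschitz functions; compare \cite{ACP10,AM,MP}.

\subsection{Gauges and smoothing}

All constructions below are uniform in the given computable functions and rational parameters.

\begin{definition}
A \emph{gauge} is a computable $1$-Lipschitz function $\rho:\R^n\to[0,1]$ that is positive on $E_\mu$.
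\end{definition}

A perturbation that is small relative to a gauge hardly affects slopes at scales above the gauge. Indeed, since $\rho(x)+\rho(x+th)\le2\rho(x)+t$,
\begin{equation}\label{e:gauge}
|g|\le\delta\rho\ \text{ and }\ t\ge\rho(x)\quad\Longrightarrow\quad|\Delta_tg(x,h)|\le3\delta .
\end{equation}

For $j\ge0$, let $\theta_j:\R\to[0,1]$ be the continuous function that equals $1$ at $2^{-j}$, vanishes outside $(2^{-j-1},2^{-j+1})$, and is affine on the two intervals in between. Given a gauge $\rho$, put $\chi_j=\theta_j\circ\rho$. Then $\Lip(\chi_j)\le2^{j+1}$ and $\chi_j\le2^{j+1}\rho$. At a point where $\rho>0$, the $\chi_j$ sum to $1$ and at most two of them are nonzero.

\begin{lemma}\label{l:glue}
Let $\rho$ be a gauge and let $\delta>0$ be rational. Let $g_j:\R^n\to\R^n$ be uniformly computable, with $|g_j|\le\delta4^{-j-1}$. Then $g=\sum_j\chi_jg_j$ is computable, $|g|\le\delta\rho$, and for all $x,t,h$,
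\[
\Big|\Delta_tg(x,h)-\sum_j\chi_j(x)\Delta_tg_j(x,h)\Big|\le\delta .
\]
\end{lemma}

\begin{proof}
The series converges uniformly at a computable rate. With $y=x+th$, the expression to be estimated is $t^{-1}|\sum_j(\chi_j(y)-\chi_j(x))g_j(y)|$. Both bounds now follow from $\sum_j2^{j+1}4^{-j-1}=1$.
\end{proof}

\begin{lemma}\label{l:smooth}
Let $f:\R^n\to\R^n$ be computable with $\Lip(f)\le L\le2$. Let $\rho$ be a gauge, let $W=\{\rho>0\}$, and let $\delta\in(0,1)$ be rational. We can compute a map $\tilde f:\R^n\to\R^n$, a gauge $d\le\rho$ with $\{d>0\}=W$, and a matrix-valued function $A$ on $W$ with $\|A\|\le L$, such that:
\begin{enumerate}
\item[(a)] $|\tilde f-f|\le\delta\rho$ and $\Lip(\tilde f)\le L+\delta$;
\item[(b)] if $0<t\le d(x)$, then $x+th\in W$ and
\[
|\Delta_t\tilde f(x,h)-A(x)h|\le2\delta,\qquad\|A(x+th)-A(x)\|\le\delta t/d(x).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
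Let $f_j$ be the convolution of $f$ with a standard computable mollifier of radius $\delta4^{-j-1}/2$. Then $f_j$ and $Df_j$ are uniformly computable, and
\[
|f_j-f|\le\delta4^{-j-1},\qquad\|Df_j\|\le L,\qquad\Lip(Df_j)\le C4^j/\delta,
\]
where the integer $C$ depends only on the mollifier. Put $K=4C/\delta$. If $\chi_j(x)\ne0$, then $2^j<2/\rho(x)$, so
\begin{equation}\label{e:active}
\Lip(Df_j)\le K/\rho(x)^2\quad\text{and}\quad\Lip(\chi_j)\le4/\rho(x).
\end{equation}
Define
\[
\tilde f=f+\sum_j\chi_j\,(f_j-f),\qquad A=\sum_j\chi_j\,Df_j,\qquad d=\frac{\delta\rho^2}{K+32}.
\]
By Lemma \ref{l:glue}, $|\tilde f-f|\le\delta\rho$. By the same lemma, $\Delta_t\tilde f(x,h)$ is within $\delta$ of $\sum_j\chi_j(x)\Delta_tf_j(x,h)$ if $x\in W$, and within $\delta$ of $\Delta_tf(x,h)$ otherwise. This proves (a).

Let $0<t\le d(x)$ and $y=x+th$. Then $y\in W$, because $d\le\rho/32$. If $\chi_j(x)\ne0$, then \eqref{e:active} gives $|\Delta_tf_j(x,h)-Df_j(x)h|\le Kt/\rho(x)^2\le\delta$, and the first estimate in (b) follows. Since the $\chi_j$ sum to $1$ at both $x$ and $y$,
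\[
\sum_j|\chi_j(y)-\chi_j(x)|=2\sum_j(\chi_j(x)-\chi_j(y))_+\le16t/\rho(x).
\]
Hence $\|A(y)-A(x)\|\le Kt/\rho(x)^2+16Lt/\rho(x)\le\delta t/d(x)$.
\end{proof}

\subsection{Perturbations below a gauge}

We now fit the maps of Section \ref{s:transport} under a given gauge. We also compute a second gauge, which lies below the scale of the resulting steep slopes.

\begin{lemma}\label{l:perturb}
Given a gauge $\rho$ and a rational $\eta\in(0,1)$, we can compute a map $v:\R^n\to\R^n$ and a gauge $\rho'\le\rho$ such that:
\begin{enumerate}
\item[(a)] $|v|\le\eta\rho$ and $\Lip(v-\frac12I)\le\frac12+\eta$;
\item[(b)] for each $z\in E_\mu$ there are $r\in[\rho'(z),\rho(z)]$ and $e$ such that
\[
|\Delta_rv(z,h)|\ge\tfrac12\ip eh_+^2-\eta\quad\text{for all }h;
\]
\item[(c)] $|\Delta_sv(x,h)-\Delta_tv(x,h)|\le\eta$ whenever $0<s,t\le\rho'(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=\eta/16$, $\delta_j=\delta4^{-j-1}/n$ and $g_j=\nabla u_{\delta_j}$. By Fact \ref{f:basic}(c) and Lemma \ref{l:computable}, we may apply Lemma \ref{l:glue} to $g=\sum_j\chi_jg_j$. Together with Fact \ref{f:basic}(a), it gives
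\[
|g|\le\delta\rho,\qquad\Lip(g-\tfrac12I)\le\tfrac12+2\delta,\qquad\Lip(g)<\tfrac54 .
\]
For $r\ge0$ define
\begin{align*}
\Gamma(x,r,e)&=\min_{|h|=1}\Big(|g(x+rh)-g(x)|-r\big(\tfrac12\ip eh_+^2-4\delta\big)\Big),\\
\gamma(x)&=\max\{\Gamma(x,r,e):\ 0\le r\le1,\ |e|=1\}.
\end{align*}
The function $\gamma$ is computable and $4$-Lipschitz. It is nonnegative, as $r=0$ is allowed.

Suppose $\Gamma(x,r,e)>0$. Then $r>0$, and taking $h=e$ gives
\[
\Gamma(x,r,e)\le r\big(|\Delta_rg(x,e)|-\tfrac14\big)\le r .
\]
In particular $|\Delta_rg(x,e)|>\frac14>3\delta$, so $r<\rho(x)$ by \eqref{e:gauge}. We have shown that
\begin{equation}\label{e:scale}
\Gamma(x,r,e)>0\quad\Longrightarrow\quad\Gamma(x,r,e)\le r<\rho(x)\le1 .
\end{equation}
It follows that $\gamma\le\rho$.

Let $z\in E_\mu$. Choose $j$ with $\chi_j(z)\ge\frac12$, and take $r,e$ from Theorem \ref{t:steep} for $u_{\delta_j}$. Applying Fact \ref{f:basic}(b) to the other term of the sum, and then Lemma \ref{l:glue}, we obtain
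\[
\ip{\Delta_rg(z,h)}{h}\ge\tfrac12\ip eh_+^2-3\delta\quad\text{for all }h .
\]
So $\Gamma(z,r,e)\ge\delta r>0$. By \eqref{e:scale} we have $r<1$, and hence $\gamma(z)>0$. Thus $\gamma/4$ is a gauge.

Apply Lemma \ref{l:smooth} to $g-\frac12I$, the gauge $\gamma/4$, and $\delta$. Write the resulting map as $v-\frac12I$, and call the resulting gauge $\rho'$. Then $|v-g|\le\delta\gamma/4$ and $\Lip(v-\frac12I)\le\frac12+3\delta$, which gives (a). Lemma \ref{l:smooth}(b) gives (c), with the bound $4\delta$. For (b), choose $r,e$ attaining $\gamma(z)$. By \eqref{e:scale}, $\rho'(z)\le\gamma(z)\le r<\rho(z)$. So \eqref{e:gauge} applies to $v-g$, and
\[
|\Delta_rv(z,h)|\ge|\Delta_rg(z,h)|-3\delta\ge\tfrac12\ip eh_+^2-7\delta .\qedhere
\]
\end{proof}

\subsection{Construction of the map}

Put $c_n=2^{-n^2-1}$. The next lemma is one stage of the construction.

\begin{lemma}\label{l:stage}
Let $f:\R^n\to\R^n$ be computable with $\Lip(f)\le L$, where $1\le L\le2$. Let $\rho$ be a gauge and let $\delta\in(0,1)$ be rational. We can compute a map $f^+:\R^n\to\R^n$ and a gauge $\rho^+\le\rho$ such that:
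\begin{enumerate}
\item[(a)] $|f^+-f|\le2\delta\rho$ and $\Lip(f^+)\le L+7\delta$;
\item[(b)] for each $z\in E_\mu$ there are $r,R\in[\rho^+(z),\rho(z)]$ and $e$ such that
\[
|\Delta_rf^+(z,h)-\Delta_Rf^+(z,h)|\ge c_n\ip eh_+^2-14\delta\quad\text{for all }h.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $W,\tilde f,d,A$ from Lemma \ref{l:smooth}.

\smallskip
\noindent\emph{Definition of $f^+$.}
List as $A_1,\dots,A_N$ the $n\times n$ matrices whose entries are integer multiples of $\delta/n$ in $[-3,3]$. Compute polar decompositions $A_i=O_iS_i$. This is possible even when $A_i$ is singular: a rational matrix has a polar decomposition with real algebraic entries, and we can search for one. For $x\in W$ let
\[
\varphi_i(x)=\prod_{a,b=1}^n\Big(1-\frac n\delta\,\big|A(x)_{ab}-(A_i)_{ab}\big|\Big)_+ .
\]
These functions sum to $1$, and at most $2^{n^2}$ of them are nonzero at any point. If $\varphi_i(x)\ne0$, then $\|A(x)-A_i\|\le\delta$. By Lemma \ref{l:smooth}(b),
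\begin{equation}\label{e:phi}
|\varphi_i(x+th)-\varphi_i(x)|\le n^3t/d(x)\quad\text{for }0<t\le d(x).
\end{equation}

Let $\eta=\delta/(n^3N)$ and $d_1=d$. For $i=1,\dots,N$ in turn, apply Lemma \ref{l:perturb} to $d_i$ and $\eta$, obtaining a map $v_i$ and a gauge $d_{i+1}\le d_i$. Set $\rho^+=d_{N+1}$ and
\[
f^+=\tilde f-\sum_{i=1}^N\varphi_i\,O_iv_i ,
\]
where the sum is taken to be $0$ outside $W$. The sum has norm at most $\eta d$, so $|f^+-f|\le2\delta\rho$. The sum is also computable on all of $\R^n$. To evaluate it within $2^{-m}$ at $x$, wait until either $d(x)<2^{-m}$ or $d(x)>0$ is confirmed. Output $0$ in the first case, and use the formula in the second.

Let $0<t\le d(x)$ and $y=x+th$. Then $|v_i(y)|\le\eta d(y)\le2\eta d(x)$, so \eqref{e:phi} gives $\sum_i|\varphi_i(y)-\varphi_i(x)|\,|v_i(y)|\le2\delta t$. Combining this with Lemma \ref{l:smooth}(b), we get
\begin{equation}\label{e:expansion}
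\Big|\Delta_tf^+(x,h)-\sum_i\varphi_i(x)\big(A(x)h-O_i\Delta_tv_i(x,h)\big)\Big|\le4\delta .
\end{equation}

\smallskip
\noindent\emph{The Lipschitz bound.}
If $\varphi_i(x)\ne0$, then the eigenvalues of $S_i$ lie in $[0,L+\delta]$. As $L\ge1$, this gives $\|S_i-\frac12I\|\le L+\delta-\frac12$, and so
\[
|A(x)h-O_i\Delta_tv_i(x,h)|\le\delta+|S_ih-\tfrac12h|+|\Delta_tv_i(x,h)-\tfrac12h|\le L+3\delta .
\]
By \eqref{e:expansion}, $|\Delta_tf^+(x,h)|\le L+7\delta$ when $x\in W$ and $t\le d(x)$. When $x\notin W$, we have $\rho(x+th)\le t$, so $|f^+-f|\le2\delta\rho$ gives $|\Delta_tf^+(x,h)|\le L+2\delta$ for all $t$. Thus every $x\in\R^n$ has a neighbourhood on which $|f^+(y)-f^+(x)|\le(L+7\delta)|y-x|$. Compactness of line segments now gives $\Lip(f^+)\le L+7\delta$.

\smallskip
\noindent\emph{The oscillation.}
Let $z\in E_\mu$, and choose $i$ with $\varphi_i(z)\ge2^{-n^2}$. Take $r\in[d_{i+1}(z),d_i(z)]$ and $e$ from Lemma \ref{l:perturb}(b) for $v_i$, and let $R=d_i(z)$. Put $D_l=\Delta_rv_l(z,h)-\Delta_Rv_l(z,h)$. There are three cases.
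\begin{itemize}
\item If $l<i$, then $r,R\le d_{l+1}(z)$, so $|D_l|\le\eta$ by Lemma \ref{l:perturb}(c).
\item If $l>i$, then $r,R\ge d_l(z)$ and $|v_l|\le\eta d_l$, so $|D_l|\le6\eta$ by \eqref{e:gauge}.
\item If $l=i$, then $|\Delta_Rv_i(z,h)|\le3\eta$ by \eqref{e:gauge}, so $|D_i|\ge\frac12\ip eh_+^2-4\eta$.
\end{itemize}
Now use \eqref{e:expansion} with $t=r$ and with $t=R$. Since the $O_l$ are orthogonal,
\begin{align*}
|\Delta_rf^+(z,h)-\Delta_Rf^+(z,h)|
&\ge\varphi_i(z)|D_i|-\sum_{l\ne i}\varphi_l(z)|D_l|-8\delta\\
&\ge c_n\ip eh_+^2-6\eta-8\delta .
\end{align*}
As $\eta\le\delta$, this proves (b).
\end{proof}

\begin{theorem}\label{t:measure}
For every computable probability measure $\mu$ on $\T^n$ there is a computable $2$-Lipschitz map $f:\R^n\to\R^n$ with the following property. For each $z\in E_\mu$ there is a unit vector $e$ such that
\[
\limsup_{s,t\to0^+}|\Delta_sf(z,h)-\Delta_tf(z,h)|\ge c_n\ip eh_+^2\quad\text{for all unit vectors }h.
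\]
In particular, $f$ has no directional derivative at $z$ in any direction outside $e^\perp$.
\end{theorem}

\begin{proof}
Let $\delta_k=2^{-k-4}$ and $L_k=1+7\sum_{l<k}\delta_l$ for $k\ge0$, so that $1\le L_k<2$. Start with $f_0=0$ and $\rho_0=1$. Apply Lemma \ref{l:stage} to $f_k,L_k,\rho_k,\delta_k$, and set
\[
f_{k+1}=f_k^+,\qquad\rho_{k+1}=\rho_k^+/2 .
\]
By induction, $\Lip(f_k)\le L_k$ and $\rho_k\le2^{-k}$. The $f_k$ are uniformly computable and $|f_{k+1}-f_k|\le2\delta_k$, so they converge to a computable $2$-Lipschitz map $f$. Furthermore,
\[
|f-f_{k+1}|\le\sum_{l>k}2\delta_l\rho_l\le2\delta_k\rho_{k+1}=\delta_k\rho_k^+ .
\]

Let $z\in E_\mu$, and let $r_k,R_k,e_k$ be given by Lemma \ref{l:stage}(b) at stage $k$. Both scales lie in $[\rho_k^+(z),2^{-k}]$. Applying \eqref{e:gauge} to $f-f_{k+1}$ at each of them, we get
\[
|\Delta_{r_k}f(z,h)-\Delta_{R_k}f(z,h)|\ge c_n\ip{e_k}{h}_+^2-20\delta_k\quad\text{for all }h.
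\]
Any limit point $e$ of the sequence $(e_k)$ is as required. If $h\notin e^\perp$, then one of $h,-h$ has positive inner product with $e$, and the one-sided derivative in that direction does not exist.
\end{proof}

\subsection{Applications to computable randomness and to null sets}\label{ss:application}

A \emph{martingale} is a function $M:2^{<\omega}\to[0,\infty)$ with $M(\sigma0)+M(\sigma1)=2M(\sigma)$. It \emph{succeeds} on $Z\in2^\omega$ if it is unbounded on the initial segments of $Z$. A \emph{binary expansion} of $z\in\R^n$ is an interleaved sequence $Z=Z_1\oplus\dots\oplus Z_n$ with $\pi(z)=\pi(0.Z_1,\dots,0.Z_n)$. The point $z$ is \emph{computably random} if no computable martingale succeeds on a binary expansion of $z$.

\begin{proof}[Proof of Theorem \ref{t:uniform}]
We may assume that $M(\emptyset)=1$ and that $\epsilon$ is rational. Consider the measure on $2^\omega$ that gives the cylinder $[\sigma]$ mass $2^{-|\sigma|}M(\sigma)$. Let $\mu$ be its image under the computable map $Z\mapsto\pi(0.Z_1,\dots,0.Z_n)$. Then $\mu$ is a computable probability measure on $\T^n$. If $Z$ is a binary expansion of $z$, then
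\[
\mu\big(\pi B_{\sqrt n\,2^{-k}}(z)\big)\ge2^{-nk}M(Z{\upharpoonright}nk)\quad\text{for all }k.
\]
A martingale can at most double in one step. So if $M$ succeeds on $Z$, the numbers $M(Z{\upharpoonright}nk)$ are unbounded, and $z\in E_\mu$. With $f$ from Theorem \ref{t:measure}, the map $I+\frac\epsilon2f$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The implication (1)$\Rightarrow$(2) is the forward half of Theorem \ref{t:galicki}. For (2)$\Rightarrow$(3), note that $LI+(f,0,\dots,0)$ is computable and monotone for any integer $L\ge\Lip(f)$. (A direct proof of (1)$\Rightarrow$(3) is in \cite{GT}.) Clearly (3)$\Rightarrow$(4), and applying (4) to each component gives (5). Finally, (5)$\Rightarrow$(1) follows from Theorem \ref{t:uniform} by contraposition.
\end{proof}

\begin{corollary}\label{c:null}
Let $E\subseteq\R^n$ be a Lebesgue null set and let $\epsilon>0$. There is a map $f:\R^n\to\R^n$ with $\Lip(f-I)\le\epsilon$ such that, at each $z\in E$, the directions in which $f$ has a directional derivative lie in a proper linear subspace.
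\end{corollary}

\begin{proof}
For $k\ge1$ choose an open set $U_k\supseteq\pi E$ with $0<\lambda(U_k)\le4^{-k}$, and let $\mu=\sum_k2^{-k}\lambda|_{U_k}/\lambda(U_k)$. The density of $\mu$ is at least $2^k$ on $U_k$, so $E\subseteq E_\mu$. The measure $\mu$ is computable relative to some oracle, and the proof of Theorem \ref{t:measure} relativises. Multiply the resulting map by $\epsilon/2$ and add $I$.
\end{proof}

\begin{remark}
Let $n\ge2$. The number of directions in Theorem \ref{t:main}(5) cannot be reduced. If $z'\in\R^{n-1}$ is computably random, then by \cite{GT} every computable Lipschitz function on $\R^n$ has its first $n-1$ partial derivatives at the non-random point $(z',0)$. Nor can the dimension of the target be reduced in the non-differentiability conclusion of Corollary \ref{c:null}: Preiss and Speight \cite{PS} constructed a null set that contains a point of differentiability of every Lipschitz map $\R^n\to\R^{n-1}$.
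\end{remark}

\end{document}
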